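\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dive}{\operatorname{div}}
\begin{document}

\title{Poincar\'e's inequality for nonsmooth vector fields:\\
the sharp regularity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be vector fields in a domain of $\R^p$, let $d$ be their
control distance, and let $s>1$ be a real number. Suppose that
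$d(x,y)\le c|x-y|^{1/s}$ locally and that the coefficients belong to
$C^{k,\beta}$, where $k+\beta=s-1$ and $0<\beta\le1$. We prove the doubling
condition and Poincar\'e's inequality, and we show that both can fail at every
lower H\"older regularity. For H\"ormander's vector fields of step $r$ this
gives Poincar\'e's inequality with coefficients in $C^{r-1}$, and even in
$C^{r-2,1}$. More generally, it is enough that the fields be Lipschitz
continuous and that their distributional commutators of length at most $r$ be
bounded and satisfy a suitable form of H\"ormander's condition. The endpoint
subelliptic estimate in $H^{1/r}$ holds in the same class.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}

Let
\[
X_i=\sum_{j=1}^p b_{ij}(x)\,\partial_{x_j},\qquad i=1,\dots,n,
\]
be real vector fields in a domain $\Omega\subset\R^p$, with control distance
$d$ and metric balls $B(x,\rho)$. H\"ormander's condition of step $r$ requires
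the commutators of length at most $r$ to span $\R^p$ at each point. For smooth
coefficients it has three basic consequences, valid locally and for small
radii:
\begin{gather}
d(x,y)\le c\,|x-y|^{1/r},\label{FP}\\
|B(x,2\rho)|\le c\,|B(x,\rho)|,\label{doubling}\\
\int_{B(x,\rho)}|u-u_{B(x,\rho)}|\le c\,\rho\int_{B(x,\lambda\rho)}|Xu|.
\label{poincare}
\end{gather}
Here $u_B$ is the mean of $u$ on $B$ and $|Xu|^2=\sum_i|X_iu|^2$. For the first
two see Nagel--Stein--Wainger \cite{NSW}; the third is Jerison's theorem
\cite{J}.

Only $r-1$ derivatives of the $b_{ij}$ enter H\"ormander's condition. None
enters \eqref{FP}, which is the containment condition of Fefferman--Phong
\cite{FP} and is meaningful also for noninteger exponents. We ask how much
regularity is needed to deduce \eqref{doubling} and \eqref{poincare} from
either of these conditions.

\subsection{Previous results}

1. \emph{General systems of step $r$.} Bramanti, Brandolini and Pedroni
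\cite{BBP} proved \eqref{FP} and \eqref{doubling} for coefficients in
$C^{r-1}$, and \eqref{poincare} for coefficients in $C^{r-1,1}$. In the class
$C^{r-1}$ they obtained \eqref{poincare} only with an extra term containing the
Euclidean gradient of $u$. Montanari and Morbidelli, after treating step two in
\cite{MM1}, proved a ball-box theorem and \eqref{poincare} for $C^{r-2,1}$
fields having two further derivatives along the $X_i$ \cite{MM2}. In \cite{MM3}
they did the same for $C^1$ fields whose derivatives along the $X_i$, up to
order $r-1$, are $d$-Lipschitz and whose commutators of length at most $r$ are
continuous. In all these proofs of \eqref{poincare} the commutators of length
$r$ are Lipschitz continuous along the $X_i$. Thus the hypotheses control one
commutator more than H\"ormander's condition involves.

2. \emph{Connectivity with bounded commutators.} Using set-valued brackets,
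Rampazzo--Sussmann \cite{RS} (step two) and Feleqi--Gupta--Rampazzo \cite{FGR}
(any step) proved Chow's theorem, with the exponent $1/r$, when the longest
commutators are only bounded. These results do not give \eqref{doubling} or
\eqref{poincare}.

3. \emph{Systems with a special structure.} Poincar\'e inequalities are known
for diagonal fields (Franchi--Lanconelli \cite{FL}, Sawyer--Wheeden \cite{SW}),
for some Lipschitz systems of step two (Manfredini \cite{Ma}), for the fields
attached to intrinsic Lipschitz graphs \cite{CMPS}, and for equiregular spaces
with a $C^1$ or $C^{1,\alpha}$ frame (Basalaev \cite{B1,B2}). Recently
Eriksson-Bique and Le Donne \cite{EL} proved \eqref{doubling} and
\eqref{poincare} for a family of continuous fields of filiform type. In $\R^3$
these are $\partial_x$ and $\partial_y+f(x)\partial_z$, where $f$ may be a
Weierstrass function.

\subsection{Main results}

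In terms of Euclidean regularity our result is the following.

\begin{theorem}\label{thm:intro}
Let $s>1$, and write $s-1=k+\beta$ with $k$ an integer and $0<\beta\le1$.
Assume that $b_{ij}\in C^{k,\beta}_{\rm loc}(\Omega)$ and that
$d(x,y)\le c|x-y|^{1/s}$ locally. Then \eqref{doubling} and \eqref{poincare}
hold locally, for small radii. For every $s>1$, both conclusions can fail if
the coefficients are only assumed to be of class $C^\gamma$ for all
$\gamma<s-1$.
\end{theorem}

For instance, \emph{any} Lipschitz system with $d(x,y)\le c|x-y|^{1/2}$
satisfies Poincar\'e's inequality. The range $1<s<2$ concerns H\"older fields,
whose integral curves need not be unique. It includes the three-dimensional
Weierstrass examples of \cite{EL}.

For $s\ge2$ we prove more (Theorem \ref{thm:main}): apart from Lipschitz
continuity, regularity is required of the commutators only. We also prove a
connectivity theorem in that class (Theorem \ref{thm:chow}). Together they give:

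\begin{corollary}\label{cor:intro}
Let $r\ge2$ be an integer. Assume that the $X_i$ are locally Lipschitz and that
their distributional commutators of length at most $r$ are continuous and span
$\R^p$ at each point. Then \eqref{FP}, \eqref{doubling} and \eqref{poincare}
hold locally. The same is true if these commutators are only locally bounded
and H\"ormander's condition is understood as in Definition \ref{def:H}.
\end{corollary}

The first assertion applies to all H\"ormander's vector fields of class
$C^{r-1}$, and it contains the Poincar\'e inequalities of
\cite{BBP,MM2,MM3}. The second applies to $C^{r-2,1}$ fields satisfying the
set-valued condition of \cite{RS,FGR}. A simple example is $\partial_x$,
$\partial_y+a(x,y,z)\partial_z$, where $a$ is any Lipschitz function with
$\partial_xa\ge1$ a.e. Boundedness of the commutators cannot be replaced by
membership in every $L^q$, $q<\infty$ (Theorem \ref{thm:sharp}).

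We do not prove a ball-box theorem, and we do not consider a drift term. The
results in item 3 above exploit their particular structure and are not, in
general, special cases of ours.

\subsection{Logical structure of the paper}

The assumptions are stated in \S\ref{sec:setting}. In \S\ref{sec:flows} we
show that the flows of the $X_i$ at scale $\rho$ can be replaced, up to a
Euclidean error $O(\rho^s)$, by a finite-dimensional family of maps. From this
we deduce in \S\ref{sec:doubling} the doubling condition, and the fact that the
flows are H\"older continuous for $d$ in a scale-invariant way. Connectivity is
proved in \S\ref{sec:chow}.

Poincar\'e's inequality is proved in \S\ref{sec:poincare}. We use neither
lifting nor a parametrization of the balls. Instead, we move small sets along
the flows, at the price of an error given by the oscillation of $u$ at a much
smaller scale, and then absorb this error. The same scheme, with mollified
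fields, handles $1<s<2$ in \S\ref{sec:holder}. Counterexamples and applications
occupy \S\S\ref{sec:examples}--\ref{sec:appl}. An Appendix contains a formula
for Lipschitz flows.

Several ingredients have classical origins. Integration along measure
controlled families of curves is the method of \cite{FL,LM}. The absorption of
errors in a supremum over scales is modelled on \cite[\S4]{H}. The expansion in
Lemma \ref{lem:expansion} is a form of the chronological calculus \cite{AG},
close to the formulas of \cite{MM2,MM3}. Lemma \ref{lem:onto} follows the idea
of the orbit theorem \cite{Su}. The selection of a good scale from polynomial
growth is familiar from geometric group theory \cite{G}.

\section{The control distance and the assumptions}\label{sec:setting}

\textbf{Notation.} The $X_i$ are always continuous. A \emph{control} is a
bounded measurable map $a:[0,1]\to\R^n$, and $\|a\|$ is the essential supremum
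of its Euclidean norm. The distance $d(x,y)$ is the infimum of $\|a\|$ over the
controls for which
\[
\gamma'=\sum_ia_i(t)X_i(\gamma),\qquad\gamma(0)=x,\quad\gamma(1)=y
\]
has an absolutely continuous solution in $\Omega$. Up to a factor $\sqrt n$,
this is the distance $d_1$ of \cite{BBP}. We write $B(x,\rho)$ for open
$d$-balls and $U(x,\rho)$ for open Euclidean balls. If $B=B(x,\rho)$, then
$\lambda B=B(x,\lambda\rho)$.

If $X$ is locally Lipschitz and $Y\in L^\infty_{\rm loc}$, the commutator
$[X,Y]$ is the distribution with components
\[
[X,Y]^k=\dive(Y^kX)-Y^k\dive X-Y\cdot\nabla X^k .
\]
For $I=(i_1,\dots,i_k)$ put $|I|=k$ and $iI=(i,i_1,\dots,i_k)$. We set
$X_{[i]}=X_i$ and, as long as $X_{[I]}\in L^\infty_{\rm loc}$,
$X_{[iI]}=[X_i,X_{[I]}]$.

\medskip
\textbf{Assumptions (A$_s$).} If $1<s<2$, the $X_i$ belong to
$C^{0,s-1}_{\rm loc}(\Omega)$. If $s\ge2$, write $s=r+\alpha$ with $r$ an
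integer and $0\le\alpha<1$. We then require:
\begin{itemize}
\item[(A1)] the $X_i$ are locally Lipschitz;
\item[(A2)] $X_{[I]}\in L^\infty_{\rm loc}(\Omega)$ for $|I|\le r$;
\item[(A3)] if $\alpha>0$ and $|I|=r$, then
$|X_{[I]}(x)-X_{[I]}(y)|\le c\,d(x,y)^\alpha$ locally.
\end{itemize}

\textbf{Assumption (C$_s$).} Each point of $\Omega$ has a neighborhood in which
$d(x,y)\le c|x-y|^{1/s}$.

\medskip
Locally we always have $|x-y|\le c\,d(x,y)$. Hence under (C$_s$) the distance
$d$ is continuous and induces the Euclidean topology. The same inequality shows
that the regularity assumed in Theorem \ref{thm:intro} implies (A$_s$). Note
that (A$_2$) is just Lipschitz continuity.

\begin{theorem}[Doubling condition and Poincar\'e's inequality]\label{thm:main}
Let $s>1$ and assume {\rm(A$_s$)} and {\rm(C$_s$)}. For every
$\Omega'\Subset\Omega$ there are $c,\rho_0>0$ such that \eqref{doubling} and
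\eqref{poincare} hold, with $\lambda=46$, for all $x\in\Omega'$,
$\rho\le\rho_0$ and $u\in C^1(B(x,\lambda\rho))$.
\end{theorem}

\textbf{Localization and constants.} Fix $\Omega'\Subset\Omega''\Subset\Omega$.
Multiplying by a cutoff equal to $1$ near $\overline{\Omega''}$, we may suppose
that the $X_i$ are defined in $\R^p$, bounded, and globally Lipschitz (H\"older
if $s<2$). This does not alter the small balls centered near $\Omega'$. The
remaining hypotheses are used only in $\Omega''$.

Each argument below starts from points of $\Omega'$ and involves only points at
Euclidean distance $O(\rho)$ from them. We always take $\rho$ so small that
these points lie in $\Omega''$, and all estimates refer to such points. Since
$\Omega'$ is arbitrary, a statement already proved may be applied on a slightly
larger set.

The constants $C$, $c$, and those implied by $O(\cdot)$, depend only on
$p,n,s,\Omega',\Omega''$ and the bounds in the assumptions. They do not depend
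on the auxiliary parameters $\eps,\delta,m,M$ before these are fixed. The upper
bound for $\rho$ may depend on those parameters.

\section{Flows and commutators}\label{sec:flows}

In \S\S\ref{sec:flows}--\ref{sec:chow} we assume (A$_s$) with $s\ge2$.
Assumption (C$_s$) is used only where it is mentioned.

Let $\Phi^a_t$ be the flow of $\sum a_i(t)X_i$, and put
\[
\F(T)=\{\Phi^a_1:\ \|a\|\le T\}.
\]
Reparametrization shows that $\F(T)$ is closed under inversion, that it
contains $\Phi^a_t$ whenever $\|a\|\le T$, and that
$\F(T)\circ\F(T')\subset\F(T+T')$. If $\Phi\in\F(T)$, then
$d(x,\Phi x)\le T$. Conversely, if $d(x,y)<T$, then $y=\Phi x$ for some
$\Phi\in\F(T)$. By Gronwall's lemma, for $T\le1$,
\begin{equation}\label{gronwall}
\sup|\Phi-\id|+\operatorname{Lip}(\Phi-\id)\le CT\qquad(\Phi\in\F(T)).
\end{equation}
So for small $T$ these maps are $2$-bilipschitz, and their Jacobian is
$1+O(T)$ and lies in $[\frac12,2]$.

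For a bilipschitz map $\Phi$ let $\Phi^*Y=(D\Phi)^{-1}\,Y\circ\Phi$. This is
defined a.e., and $(\Phi\circ\Psi)^*=\Psi^*\Phi^*$. The next lemma is proved in
the Appendix.

\begin{lemma}\label{lem:pull}
If $Y$ and $[X_1,Y],\dots,[X_n,Y]$ are locally bounded, then
\[
(\Phi^a_t)^*Y=Y+\int_0^t\sum_ia_i(\tau)\,(\Phi^a_\tau)^*[X_i,Y]\,d\tau
\qquad\text{a.e.}
\]
\end{lemma}

To iterate this formula, let $V$ be the Euclidean space with orthonormal basis
$\{e_I\}_{1\le|I|\le r}$. Define linear maps $L_i:V\to V$ by $L_ie_I=e_{iI}$
if $|I|<r$ and $L_ie_I=0$ if $|I|=r$. For $v=\sum v_Ie_I$ put
\[
\pi_\rho(v)=\sum_Iv_I\,\rho^{|I|}X_{[I]}.
\]
No relation is imposed among the $e_I$, so we shall never need the Jacobi
identity. For a control $a$, let $S^a_t$ solve
$\dot S=S\sum_ia_i(t)L_i$ with $S_0=\id$.

\begin{lemma}\label{lem:expansion}
Let $\|a\|\le T$ and $v\in V$, and write
\[
(\Phi^{\rho a}_t)^*\pi_\rho(v)=\pi_\rho(S^a_tv)+R_t(v).
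\]
Let $\N(Z)$ denote either the essential supremum of $|Z|$, or $|\fint_AZ|$ for
a fixed set $A$. Then
\begin{equation}\label{remainder}
\N(R_t(v))\le C_T|v|\rho^r
\sup\bigl\{\N(\Psi^*X_{[J]}-X_{[J]}):\ |J|=r,\ \Psi\in\F(T\rho)\bigr\}.
\end{equation}
In particular $|R_t(v)|\le C_T|v|\rho^s$ a.e.
\end{lemma}

\begin{proof}
If $|I|=r$, then $S^a_te_I=e_I$, so
$R_t(e_I)=\rho^r\bigl((\Phi^{\rho a}_t)^*X_{[I]}-X_{[I]}\bigr)$. If $|I|<r$,
Lemma \ref{lem:pull} and the equation for $S^a$ give
\[
R_t(e_I)=\int_0^t\sum_ia_i(\tau)R_\tau(e_{iI})\,d\tau .
\]
Descending induction on $|I|$ proves \eqref{remainder}. For the last assertion,
\eqref{gronwall} gives $\Psi^*X_{[J]}=X_{[J]}\circ\Psi+O(T\rho)$. Moreover
$X_{[J]}\circ\Psi-X_{[J]}=O((T\rho)^\alpha)$, by (A2) if $\alpha=0$ and by
(A3) otherwise.
\end{proof}

By a \emph{path} we mean a family $\Psi_\tau$, $0\le\tau\le1$, of
$2$-bilipschitz homeomorphisms of $\R^p$ which is Lipschitz in $(\tau,x)$. Its
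\emph{velocity} is
\[
W_\tau=(D\Psi_\tau)^{-1}\partial_\tau\Psi_\tau .
\]
The map $(\tau,x)\mapsto(\tau,\Psi_\tau x)$ is bilipschitz, so the chain rule
holds a.e.\ for compositions of paths and of their inverses. Thus the velocity
of $\Phi^a_\tau$ is $\sum a_i(\tau)(\Phi^a_\tau)^*X_i$, and the velocity of
$\Psi_\tau\circ\widetilde\Psi_\tau$ is
$\widetilde\Psi_\tau^*W_\tau+\widetilde W_\tau$. Also,
\[
\partial_\tau(\Psi_\tau\circ\widetilde\Psi_\tau^{-1})
=\bigl[D\Psi_\tau(W_\tau-\widetilde W_\tau)\bigr]\circ\widetilde\Psi_\tau^{-1}.
\]
Integrating in $\tau$ we obtain
\begin{equation}\label{compare}
|\Psi_1-\widetilde\Psi_1|\le2\operatorname*{ess\,sup}|W-\widetilde W|
\qquad\text{if }\Psi_0=\widetilde\Psi_0 .
\end{equation}
This holds first at almost every point and then, by continuity, at every point.

Given indices $i_1,\dots,i_N$ and $t\in\R^N$, put
\[
F_t=\exp(t_NX_{i_N})\circ\dots\circ\exp(t_1X_{i_1}),
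\]
and define a linear map $\omega(t):\R^N\to V$ by
\[
\omega(t)\zeta=\sum_{k=1}^N\zeta_k\,e^{t_1L_{i_1}}\cdots e^{t_kL_{i_k}}e_{i_k}.
\]

\begin{lemma}\label{lem:onto}
There are $N$, $i_1,\dots,i_N$ and $t^0\in\R^N$, depending only on $n$ and $r$,
such that $\omega(t^0)$ is onto and $F_{\rho t^0}=\id$ for all $\rho$.
\end{lemma}

\begin{proof}
The vectors $e^{\tau_1L_{j_1}}\cdots e^{\tau_lL_{j_l}}e_j$, with $0\le l<r$,
span $V$: applying $\partial_{\tau_1}\cdots\partial_{\tau_l}$ at $\tau=0$ gives
$e_{(j_1,\dots,j_l,j)}$. Choose a basis of $V$ among them. To each vector of the
basis attach the list of pairs (index, time)
\[
(j_1,\tau_1),\dots,(j_l,\tau_l),\ (j,0),\ (j_l,-\tau_l),\dots,(j_1,-\tau_1),
\]
and concatenate these lists. The product of the exponentials over each list is
the identity, both for the $X_i$ and for the $L_i$. Hence $F_{\rho t^0}=\id$,
and the column of $\omega(t^0)$ at the middle of each list is the chosen
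vector.
\end{proof}

We fix these data, together with a closed ball $Q$ centered at $t^0$ on which
$\omega(t)$ has a smooth right inverse $P(t)$. Let $\kappa\in(0,1]$ be such
that $\kappa\max_Q\|P\|$ is less than the radius of $Q$, and let $T_0\ge2$
bound $\sum|t_k|$ on $Q$. Then $F_{\rho t}\in\F(T_0\rho)$ for $t\in Q$.

Let $t(\tau)$ be a Lipschitz curve in $Q$, and let $F^k$ denote the composition
of the first $k$ flows in $F$. By the rule for compositions and Lemma
\ref{lem:expansion}, the velocity of $F_{\rho t(\tau)}$ is
\begin{equation}\label{velF}
\sum_k\dot t_k\,(F^k_{\rho t})^*(\rho X_{i_k})
=\pi_\rho\bigl(\omega(t)\dot t\,\bigr)+R_\tau .
\end{equation}
Here $R_\tau$ satisfies \eqref{remainder} with $T=T_0$ and with $|\dot t|$ in
place of $|v|$. In particular $R_\tau=O(|\dot t|\rho^s)$.

\begin{definition}
A path is \emph{of type $(\rho,\eps)$} if there is a measurable map
$v:[0,1]\to V$ such that, a.e.,
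\[
|v(\tau)|\le\eps,\qquad|W_\tau-\pi_\rho(v(\tau))|\le\eps\rho^s .
\]
\end{definition}

\begin{proposition}[Approximation of paths]\label{prop:track}
Let $\Psi_\tau$ be a path of type $(\rho,\eps)$, with $\eps\le\kappa$ and
$\Psi_0=\id$. Put $\sigma=(\eps/\kappa)^{1/s}\rho$. Then there is $t\in Q$ such
that
\[
|\Psi_1-F_{\sigma t}|\le C\sigma^s .
\]
\end{proposition}

\begin{proof}
We have $\eps\rho^s=\kappa\sigma^s$, and $(\rho/\sigma)^{|I|}\le\kappa/\eps$
for $|I|\le r$. So the path is of type $(\sigma,\kappa)$. Let $v$ be the
corresponding map and solve
\[
\dot t=P(t)v(\tau),\qquad t(0)=t^0 .
\]
By the choice of $\kappa$, the solution stays in $Q$ for $0\le\tau\le1$. The
path $F_{\sigma t(\tau)}$ starts at the identity, and by \eqref{velF} its
velocity is $\pi_\sigma(v(\tau))+O(\sigma^s)$. Now apply \eqref{compare}.
\end{proof}

\section{The doubling condition}\label{sec:doubling}

We first prove the doubling condition for the enlarged balls
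\[
\widetilde B(x,\rho)=\bigcup_{\Phi\in\F(\rho)}\Phi\bigl(U(x,\rho^s)\bigr).
\]
These are open sets, whether or not (C$_s$) holds.

\begin{proposition}\label{prop:enlarged}
For $x\in\Omega'$ and small $\rho$ we have
$|\widetilde B(x,2\rho)|\le C|\widetilde B(x,\rho)|$.
\end{proposition}

\begin{proof}
Let $y=\Phi^a_1(x+h)$, with $\|a\|\le2\rho$ and $|h|<(2\rho)^s$. For
$\bar\rho\ge2\rho$ the velocity of $\Phi^a_\tau$ is
$\sum(a_i/\bar\rho)(\Phi^a_\tau)^*\pi_{\bar\rho}(e_i)$. By Lemma
\ref{lem:expansion}, this path is of type $(\bar\rho,C\rho/\bar\rho)$. Take for
$\bar\rho$ a fixed multiple of $\rho$, so large that the type is
$(\bar\rho,\kappa)$. Proposition \ref{prop:track} gives $t\in Q$ with
\[
y=F_{\bar\rho t}(x)+O(\rho^s).
\]

Let $\{t^j\}$ be a finite $\eps$-net of $Q$, and choose $j$ with
$|t-t^j|\le\eps$. By \eqref{velF}, the path
\[
F_{\bar\rho t^j}^{-1}\circ F_{\bar\rho(t^j+\tau(t-t^j))}
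\]
is of type $(\bar\rho,C\eps)$. Fix $\eps$ so small that $C\eps\le\kappa$ and
that $\sigma=(C\eps/\kappa)^{1/s}\bar\rho$ satisfies $T_0\sigma\le\rho$. A
second application of Proposition \ref{prop:track} gives $G\in\F(\rho)$ with
\[
|F_{\bar\rho t^j}^{-1}(y)-G(x)|\le C\rho^s .
\]
The Euclidean ball of radius $C\rho^s$ has a $(\rho^s/4)$-net $\{h_l\}$ of
bounded cardinality. For some $l$,
\[
F_{\bar\rho t^j}^{-1}(y)-h_l\in U(Gx,\rho^s/2)\subset G(U(x,\rho^s))
\subset\widetilde B(x,\rho).
\]
Therefore $\widetilde B(x,2\rho)$ is covered by the sets
$F_{\bar\rho t^j}(h_l+\widetilde B(x,\rho))$. Their number is bounded, and each
has measure at most $2|\widetilde B(x,\rho)|$.
\end{proof}

Under (C$_s$) we have
$B(x,\rho)\subset\widetilde B(x,\rho)\subset B(x,C\rho)$. So Proposition
\ref{prop:enlarged}, applied a bounded number of times, proves
\eqref{doubling} for $s\ge2$.

\begin{proposition}[H\"older continuity of the flows]\label{prop:holderflow}
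Assume also {\rm(C$_s$)}. Let $x\in\Omega'$, let $\rho$ be small and
$0<\eps\le1$. If $\Phi\in\F(\rho)$ and $d(x,y)<\eps\rho$, then
\[
d(\Phi x,\Phi y)\le C\eps^{1/s}\rho .
\]
\end{proposition}

\begin{proof}
Write $y=\Phi^a_1(x)$ with $\|a\|\le\eps\rho$. The path
$\Psi_\tau=\Phi\circ\Phi^a_\tau\circ\Phi^{-1}$ starts at the identity, and
$\Psi_1(\Phi x)=\Phi y$. Its velocity is
\[
\sum_i\frac{a_i(\tau)}\rho\,(\Phi^a_\tau\circ\Phi^{-1})^*\pi_\rho(e_i).
\]
The maps $\Phi^a_\tau\circ\Phi^{-1}$ belong to the flow of a single control of
norm at most $2\rho$. By Lemma \ref{lem:expansion}, the path is of type
$(\rho,C\eps)$. If $C\eps\le\kappa$, Proposition \ref{prop:track} gives
\[
|\Phi y-F_{\sigma t}(\Phi x)|\le C\sigma^s,\qquad
\sigma=(C\eps/\kappa)^{1/s}\rho .
\]
By (C$_s$), $d(\Phi x,\Phi y)\le T_0\sigma+C\sigma$. If $C\eps>\kappa$, the
bound $d(\Phi x,\Phi y)\le3\rho$ suffices.
\end{proof}

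\section{Connectivity}\label{sec:chow}

In this section $s=r$ is an integer. Since the commutators are defined only
a.e., we need the following form of H\"ormander's condition.

\begin{definition}\label{def:H}
We say that (H$_r$) holds if for every $x_0\in\Omega$ and every
$\xi\in\R^p\setminus\{0\}$ there are constants $b_I$ such that
\[
\xi\cdot\sum_{|I|\le r}b_IX_{[I]}\ge1\qquad
\text{a.e.\ in a neighborhood of }x_0 .
\]
\end{definition}

\begin{remark}
For continuous commutators, (H$_r$) says that no $\xi\ne0$ is orthogonal to all
the vectors $X_{[I]}(x_0)$. This is the usual condition.

For $C^{r-2,1}$ fields, the condition of \cite{RS,FGR} is that every selection
from certain set-valued brackets, of length at most $r$, spans $\R^p$. Those
brackets are compact convex sets containing the essential limit values at $x_0$
of the a.e.\ defined brackets. Given $\xi\ne0$, one of these sets must miss
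$\xi^\perp$, and so it lies strictly on one side of $\xi^\perp$. In this class
every bracket of length at most $r$ is a.e.\ a linear combination of the
$X_{[I]}$. Hence that condition implies (H$_r$).
\end{remark}

\begin{theorem}[Connectivity]\label{thm:chow}
Assumptions {\rm(A$_r$)} and {\rm(H$_r$)} imply {\rm(C$_r$)}.
\end{theorem}

\begin{proof}
Fix $x_0$. The commutators are bounded and the unit sphere is compact. So we
can choose $c_0>0$ and small balls $\Omega'\Subset\Omega''$ centered at $x_0$
with this property: for each unit vector $\xi$ there is $b\in V$, $|b|\le1$,
such that $Y=\pi_1(b)$ satisfies $\xi\cdot Y\ge c_0$ a.e.\ in $\Omega''$.

We claim that for $x\in\Omega'$, $|\xi|=1$ and small $\rho$ there is a point
$x'$ with
\begin{equation}\label{step}
d(x,x')\le C_1\rho,\qquad|x'-x|\le C_1\rho^r,\qquad
\xi\cdot(x'-x)\ge c_1\rho^r,
\end{equation}
where $C_1\geq1\geq c_1>0$ are independent of $x,\xi,\rho$.

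\emph{Step 1: a map which moves points along $Y$.} Put
$v=\kappa\sum b_I\rho^{r-|I|}e_I$, so that $|v|\le\kappa$ and
$\pi_\rho(v)=\kappa\rho^rY$. Solve $\dot t=P(t)v$ with $t(0)=t^0$, and let
$\Gamma=F_{\rho t(1)}\in\F(T_0\rho)$. By \eqref{velF}, the velocity of
$F_{\rho t(\tau)}$ is $\kappa\rho^rY+R_\tau=O(\rho^r)$. Since the differential
of $F_{\rho t}$ is $\id+O(\rho)$,
\begin{equation}\label{Gamma}
\Gamma z-z=\kappa\rho^rY(z)+\int_0^1R_\tau(z)\,d\tau+O(\rho^{r+1})
\qquad\text{for a.e. }z.
\end{equation}
In particular $|\Gamma z-z|\le C\rho^r$ for every $z$. The term $R_\tau$ may be
as large as the main term, but we shall see that it has a small mean value.

\emph{Step 2: an almost invariant set.} Let
\[
A_k=\bigcup_{\Phi\in\F(kT_0\rho)}\Phi(U(x,\rho^r)),\qquad k\ge1 .
\]
Then $\widetilde B(x,\rho)\subset A_k\subset\widetilde B(x,kT_0\rho)$. Given an
integer $M$, Proposition \ref{prop:enlarged} yields $|A_{M+1}|\le CM^C|A_1|$
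for small $\rho$. So for some $k\le M$,
\[
|A_{k+1}|\le(1+\eps_M)|A_k|,\qquad\eps_M=(CM^C)^{1/M}-1 ,
\]
and $\eps_M\to0$ as $M\to\infty$. Put $A=A_k$. If $\Psi\in\F(T_0\rho)$, then
$\Psi A\subset A_{k+1}$ and $|\Psi A|=(1+O(\rho))|A|$. Hence the symmetric
difference of $A$ and $\Psi A$ has measure at most $C(\eps_M+\rho)|A|$. A change
of variables and \eqref{gronwall} give
\[
\Bigl|\fint_A(\Psi^*X_{[J]}-X_{[J]})\Bigr|\le C(\eps_M+\rho),\qquad|J|=r .
\]
By \eqref{remainder}, $|\fint_AR_\tau|\le C(\eps_M+\rho)\rho^r$. Now fix $M$
large, take $\rho$ small, and average \eqref{Gamma} over $A$. We find a point
$z\in A$ with
\[
\xi\cdot(\Gamma z-z)\ge\tfrac12c_0\kappa\rho^r .
\]

\emph{Step 3: return to $x$.} Write $z=\Phi(y)$, with $\Phi\in\F(MT_0\rho)$ and
$|y-x|<\rho^r$. Put $\Theta=\Phi^{-1}\circ\Gamma\circ\Phi$ and $x'=\Theta x$.
Applying \eqref{gronwall} to $\Theta$ and to $\Phi^{-1}$, we get
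\[
x'-x=\Theta y-y+O(\rho^{r+1})
=\Phi^{-1}(\Gamma z)-\Phi^{-1}(z)+O(\rho^{r+1})
=\Gamma z-z+O(\rho^{r+1}).
\]
Since $\Theta\in\F((2M+1)T_0\rho)$, this proves \eqref{step}.

\emph{Step 4: iteration.} Let $x\ne y$ be close to $x_0$. Apply \eqref{step}
with $\xi=(y-x)/|y-x|$ and $\rho^r=c_1C_1^{-2}|y-x|$. Then
\[
|y-x'|^2\le(1-c_1^2C_1^{-2})|y-x|^2,\qquad d(x,x')\le C|y-x|^{1/r}.
\]
Repeating the construction, we obtain points $x_j\to y$ with
$\sum_jd(x_j,x_{j+1})\le C|y-x|^{1/r}$. Join consecutive points by curves whose
controls have norms $T_j$, where $\sum T_j\le C|y-x|^{1/r}$. Run the $j$-th
curve on an interval of length $T_j/\sum T_l$. The result is a curve from $x$
to $y$ whose control has norm $\sum T_j$.
\end{proof}

\section{Poincar\'e's inequality}\label{sec:poincare}

\subsection{Absorption of the small scales}

Here $s>1$ is arbitrary. We assume only (C$_s$) and the doubling condition,
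with constant $C_D$. For $u\in C^1_0(\R^p)$ put
\[
\mu_\sigma(x)=\fint_{B(x,\sigma)}|u(x)-u(z)|\,dz,\qquad
\osc(x,\rho)=\fint_{B(x,\rho)}\fint_{B(x,\rho)}|u(y)-u(z)|\,dy\,dz .
\]
Averaging $|u(x)-u(z)|+|u(z)-u(y)|$ over $z\in B(x,\sigma)$ gives
\begin{equation}\label{pointwise}
|u(x)-u(y)|\le C\bigl(\mu_{2\sigma}(x)+\mu_{2\sigma}(y)\bigr)
\qquad\text{if }d(x,y)<\sigma .
\end{equation}
For $f\ge0$, Fubini's theorem and the doubling condition give
\begin{equation}\label{fubini}
\int_{B(x_0,R)}\Bigl(\fint_{B(w,\sigma)}f\Bigr)dw\le C_D\int_{B(x_0,R+\sigma)}f .
\end{equation}

\begin{lemma}\label{lem:absorb}
There is $\eta>0$, depending only on $C_D$, with the following property. Let
$C_*$ be a constant. Suppose that for each small $\rho$ there are numbers
$c_j\ge0$ and $0<\theta_j\le\frac14$, with $\sum_jc_j\le\eta$, such that
\begin{equation}\label{onestep}
\frac{\osc(x,\rho)}\rho\le C_*\fint_{B(x,5\rho)}|Xu|
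+\sum_jc_j\fint_{B(x,5\rho)}\frac{\mu_{\theta_j\rho}}{\theta_j\rho}
\end{equation}
for all $u\in C^1_0(\R^p)$ and all $x$ in a fixed neighborhood of
$\overline{\Omega'}$. Then \eqref{poincare} holds with $\lambda=46$, for
$x\in\Omega'$ and small $\rho$.
\end{lemma}

\begin{proof}
Fix $B=B(x_0,\rho)$ with $x_0\in\Omega'$. After multiplication by a cutoff
supported in $46B$ and equal to $1$ on $45B$, we may assume
$u\in C^1_0(\R^p)$. For $0<\sigma\le2\rho$ let
$B_\sigma=B(x_0,45\rho-22\sigma)$, and put
\[
\mathcal M=\sup_{0<\sigma\le2\rho}\frac1\sigma\int_{B_\sigma}\mu_\sigma .
\]
This is finite, because $u$ is Lipschitz and $|x-z|\le C\,d(x,z)$.

If $w,z\in B(x,\sigma)$, then $x,z\in B(w,2\sigma)\subset B(x,3\sigma)$. We
insert in $\mu_\sigma(x)$ an average over $w\in B(x,\sigma)$ and change the
order of integration, obtaining
\[
\int_{B_\sigma}\mu_\sigma\le C\int_{B(x_0,45\rho-21\sigma)}\osc(w,2\sigma)\,dw .
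\]
Now apply \eqref{onestep} with radius $2\sigma$, and then \eqref{fubini}. The
resulting integrals extend over $B(x_0,45\rho-11\sigma)$. This ball is
contained in $B_{\sigma_j}$, where $\sigma_j=2\theta_j\sigma\le\sigma/2$.
Therefore
\[
\frac1\sigma\int_{B_\sigma}\mu_\sigma
\le CC_*\int_{45B}|Xu|+C\sum_j\frac{c_j}{\sigma_j}\int_{B_{\sigma_j}}\mu_{\sigma_j}
\le CC_*\int_{45B}|Xu|+C\eta\,\mathcal M ,
\]
with $C$ depending only on $C_D$. If $C\eta\le\frac12$, it follows that
$\mathcal M\le2CC_*\int_{45B}|Xu|$. Finally $B_{2\rho}=B$, so
\[
\int_B|u-u_B|\le C\int_B\mu_{2\rho}\le2C\rho\,\mathcal M .\qedhere
\]
\end{proof}

The errors in \eqref{onestep} will be estimated as follows.

\begin{lemma}\label{lem:cells}
Let $B=B(x_0,\rho)$, $0<\theta\le\frac18$ and $\V>0$. Let $E^*(x)$ be the
sections of a symmetric measurable relation, so that $z\in E^*(x)$ if and only
if $x\in E^*(z)$. Assume that for $x\in2B$
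\[
E^*(x)\subset B(x,\theta\rho),\qquad|E^*(x)|\le C_1\V .
\]
Then the function $g(x)=\V^{-1}\int_{E^*(x)}|u(x)-u(z)|\,dz$ satisfies
\[
\int_Bg\le CC_1\int_{2B}\mu_{2\theta\rho}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{pointwise} with $\sigma=\theta\rho$. In the term containing
$\mu_{2\theta\rho}(x)$, integrate first in $z\in E^*(x)$. In the term
containing $\mu_{2\theta\rho}(z)$, note that $z\in2B$ and integrate first in
$x\in E^*(z)$.
\end{proof}

\subsection{Lipschitz vector fields}

\begin{proof}[Proof of Theorem \ref{thm:main} for $s\ge2$]
The doubling condition was proved in \S\ref{sec:doubling}, so we must verify
\eqref{onestep}. Let $B=B(x_0,\rho)$ and let $m$ be a large integer. For
$k\ge0$ define
\[
E_k(x)=\{z:\ d(\Phi x,\Phi z)<2^{-m}\rho\ \text{ for some }\Phi\in\F(2k\rho)\}.
\]
The relation $z\in E_k(x)$ is open and symmetric. The sets $E_k(x)$ increase
with $k$, starting from $E_0(x)=B(x,2^{-m}\rho)$, and
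\begin{equation}\label{shift}
\Phi(E_k(x))\subset E_{k+1}(\Phi x)\qquad\text{for }\Phi\in\F(2\rho).
\end{equation}
Proposition \ref{prop:holderflow}, with $6m\rho$ in place of $\rho$, shows that
for $x\in2B$
\[
E_{3m}(x)\subset B(x,\theta\rho),\qquad\theta=Cm\,2^{-m/s}.
\]
We take $m$ so large that $\theta\le\frac18$.

Since $|E_{3m}(x_0)|\le|B|\le C_D^m|E_0(x_0)|$, there is
$k\in\{0,3,\dots,3m-3\}$ such that
\[
|E_{k+3}(x_0)|\le C_D\V,\qquad\text{where }\V=|E_k(x_0)|\ge C_D^{-m}|B| .
\]
Put $E(x)=E_{k+1}(x)$ and $E^*(x)=E_{k+2}(x)$. Every $x\in2B$ is the image of
$x_0$ under a map of $\F(2\rho)$. Applying \eqref{shift} to this map and to its
inverse, we get
\[
|E(x)|\ge\V/2,\qquad|E^*(x)|\le2C_D\V .
\]
Thus Lemma \ref{lem:cells} applies, with a constant independent of $m$. Let $g$
be the function defined there.

Given $x,y\in B$, choose $\Phi=\Phi^a_1$ with $\|a\|\le2\rho$ and $\Phi x=y$.
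Then $\Phi(E(x))\subset E^*(y)$, and $\Phi^a_t(E(x))\subset4B$ for all $t$.
Since the Jacobians are at least $\frac12$,
\[
\int_{E(x)}|u(z)-u(\Phi z)|\,dz
\le2\rho\int_0^1\!\int_{E(x)}|Xu|(\Phi^a_tz)\,dz\,dt\le4\rho\int_{4B}|Xu| .
\]
Integrate the inequality
\[
|u(x)-u(y)|\le|u(x)-u(z)|+|u(z)-u(\Phi z)|+|u(\Phi z)-u(y)|
\]
over $z\in E(x)$. This gives
\begin{equation}\label{triangle}
\tfrac12\V\,|u(x)-u(y)|\le\V g(x)+4\rho\int_{4B}|Xu|+2\V g(y).
\end{equation}
Averaging over $x,y\in B$ and using Lemma \ref{lem:cells}, we obtain
\[
\frac{\osc(x_0,\rho)}\rho\le CC_D^m\fint_{5B}|Xu|
+C\theta\fint_{5B}\frac{\mu_{2\theta\rho}}{2\theta\rho}.
\]
Here $C$ is independent of $m$, and $\theta\to0$ as $m\to\infty$. Fixing $m$
with $C\theta\le\eta$, we have \eqref{onestep} for all small $\rho$.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:chow} together prove Corollary
\ref{cor:intro}.

\section{H\"older continuous vector fields}\label{sec:holder}

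We now prove Theorem \ref{thm:main} for $1<s<2$. Put $\beta=s-1$. The $X_i$
have no flows in general, but the balls have a simple shape. Consider the
symmetric convex bodies
\[
K(x,\rho)=\Bigl\{\sum_ia_iX_i(x)+h:\ |a|\le\rho,\ |h|\le\rho^s\Bigr\}.
\]

\begin{lemma}\label{lem:K}
We have $B(x,\rho)\subset x+K(x,C\rho)$ and $x+K(x,\rho)\subset B(x,C\rho)$.
Consequently $|B(x,\rho)|$ is comparable to $|K(x,\rho)|$, and \eqref{doubling}
holds.
\end{lemma}

\begin{proof}
By H\"older continuity, a curve starting at $x$ with control $\|a\|\le\rho$
ends at $x+\sum_i(\int_0^1a_i)X_i(x)+O(\rho^s)$. This gives the first
inclusion. For the second, follow a curve with constant control, which exists
by Peano's theorem, and correct the error $O(\rho^s)$ by means of (C$_s$). The
last assertion follows from
$K(x,\rho)\subset K(x,\ell\rho)\subset\ell^sK(x,\rho)$ for $\ell\ge1$.
\end{proof}

Let $\psi\in C_0^\infty(U(0,\frac12))$ be even and nonnegative, with integral
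$1$. Put $\phi=\psi*\psi$ and $\phi_\eps(x)=\eps^{-p}\phi(x/\eps)$, and define
$\psi_\eps$ in the same way. Let
\[
\nu_\eps(z)=\fint_{U(z,\eps)}|u(z)-u(z')|\,dz' .
\]

\begin{lemma}\label{lem:comm}
Let $Y_i=X_i*\phi_\eps$, $w=u*\phi_\eps$ and $\eps_j=2^{-j}\eps$. Then
\[
|Y_iw(x)-((X_iu)*\phi_\eps)(x)|
\le C\sum_{j\ge0}\eps_j^{\beta-1}\fint_{U(x,2\eps)}\nu_{\eps_j}.
\]
\end{lemma}

\begin{proof}
The difference equals $\int G\cdot\nabla u$, where
$G(z)=\phi_\eps(x-z)(Y_i(x)-X_i(z))$. This function is supported in
$U(x,\eps)$ and satisfies
\[
|G|\le C\eps^{\beta-p},\qquad|G(z)-G(z')|\le C\eps^{-p}|z-z'|^\beta .
\]
Write $\psi_j=\psi_{\eps_j}$. We have
$\phi_{\eps_{j+1}}-\phi_{\eps_j}=(\psi_{j+1}-\psi_j)*(\psi_{j+1}+\psi_j)$, and
$G*\phi_{\eps_j}\to G$ uniformly. Hence
\begin{multline*}
\int G\cdot\nabla u=\int(G*\psi_0)\cdot\nabla(u*\psi_0)\\
+\sum_{j\ge0}\int\bigl(G*(\psi_{j+1}-\psi_j)\bigr)\cdot
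\nabla\bigl(u*(\psi_{j+1}+\psi_j)\bigr).
\end{multline*}
In the $j$-th integral of the sum, the first factor is supported in
$U(x,2\eps)$. It is bounded by $C\eps^{-p}\eps_j^\beta$, because
$\psi_{j+1}-\psi_j$ has integral zero. The second factor is bounded by
$C\nu_{\eps_j}/\eps_j$, because $\nabla\psi$ has integral zero. The integral
preceding the sum obeys the same bounds with $j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $1<s<2$]
Again we verify \eqref{onestep}. Let $B=B(x_0,\rho)$. Take $\delta\in(0,1)$
small, and $\rho$ small in terms of $\delta$. Put
\[
\eps=\delta\rho^s,\qquad
E=\Bigl\{\sum_ia_iX_i(x_0)+h:\ |a|\le\delta\rho,\ |h|\le\delta^\beta\rho^s\Bigr\},
\qquad\V=|E| .
\]
Then $U(0,\eps)\subset E\subset U(0,C\delta\rho)$. Since
$\delta K(x_0,\rho)\subset E$, we also have $\V\ge c\delta^p|B|$. For $x\in4B$
we have $|X_i(x)-X_i(x_0)|\le C\rho^\beta$, and so
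$E\subset K(x,C\delta^{\beta/s}\rho)$. By Lemma \ref{lem:K},
\begin{equation}\label{smallcell}
x+\ell E\subset B(x,C\ell\delta^{\beta/s}\rho)\qquad(x\in4B)
\end{equation}
for every fixed $\ell\ge1$.

\emph{Step 1: moving the set $E$.} The fields $Y_i=X_i*\phi_\eps$ have the same
H\"older bound as the $X_i$, and
\[
|Y_i-X_i|\le C\eps^\beta,\qquad
\rho|DY_i|\le C\rho\,\eps^{\beta-1}=C\delta^{\beta-1}\rho^{\beta^2}.
\]
The last quantity tends to $0$ with $\rho$. Given $x,y\in B$, let $\gamma$ join
$x$ to $y$ with a control $\|a\|\le2\rho$, and let $\Phi_t$ be the flow of
$\sum a_i(t)Y_i$. For small $\rho$ the maps $\Phi_t$ are $2$-bilipschitz, with
Jacobian in $[\frac12,2]$. Gronwall's lemma gives
\[
|\Phi_tx-\gamma(t)|\le C\rho\,\eps^\beta\le C\delta^\beta\rho^s .
\]
For $z\in x+E$, the H\"older bound for the $Y_i$ gives
\[
|\Phi_tz-\Phi_tx-(z-x)|\le C\rho|z-x|^\beta\le C\delta^\beta\rho^s .
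\]
Hence $\Phi_t(x+E)\subset\gamma(t)+\ell E$, with $\ell\ge1$ independent of
$\delta$.

Put $E^*(x)=x+(\ell+1)E$. By \eqref{smallcell}, Lemma \ref{lem:cells} applies
with $\theta=C\delta^{\beta/s}$ and $C_1=(\ell+1)^p$, provided $\delta$ is
small. Since $\gamma(t)\in3B$, we also have $\Phi_t(x+E)\subset4B$. Let
$w=u*\phi_\eps$. From $U(0,\eps)\subset E$ we get
\[
\int_{x+\ell E}|u(x)-w(z)|\,dz\le\V g(x),
\]
and likewise at $y$. Integrate
\[
|u(x)-u(y)|\le|u(x)-w(z)|+|w(z)-w(\Phi_1z)|+|w(\Phi_1z)-u(y)|
\]
over $z\in x+E$, as in the proof of \eqref{triangle}, and average over
$x,y\in B$. We obtain
\begin{equation}\label{holderstep}
\frac{\osc(x_0,\rho)}\rho\le\frac{C\delta^{-p}}{|B|}\int_{4B}|Yw|
+C\theta\fint_{5B}\frac{\mu_{2\theta\rho}}{2\theta\rho}.
\end{equation}

\emph{Step 2: from $Yw$ to $Xu$.} By (C$_s$) there is $C_2$ such that
$|z-z'|<\eps_j$ implies $d(z,z')<\sigma_j$, where
$\sigma_j=C_2\eps_j^{1/s}$. Take $\delta$ so small that
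$\sigma_0=C_2\delta^{1/s}\rho\le\rho/8$. Then $4B+U(0,3\eps)\subset5B$, and
\eqref{pointwise} gives
\[
\int_{4B+U(0,2\eps)}\nu_{\eps_j}\le C\int_{5B}\mu_{2\sigma_j}.
\]
Integrate the inequality of Lemma \ref{lem:comm} over $4B$. Since
$\beta-1+1/s=\beta^2/s$, we find
\[
\int_{4B}|Yw|\le C\int_{5B}|Xu|
+C\sum_{j\ge0}\eps_j^{\beta^2/s}\int_{5B}\frac{\mu_{2\sigma_j}}{2\sigma_j}.
\]
Moreover $\sum_j\eps_j^{\beta^2/s}\le C\rho^{\beta^2}$. Substituting in
\eqref{holderstep}, we get \eqref{onestep} with $C_*=C\delta^{-p}$ and
\[
\sum_jc_j\le C\delta^{\beta/s}+C\delta^{-p}\rho^{\beta^2}.
\]
This is at most $\eta$ if we first fix $\delta$ small and then take $\rho$
small.
\end{proof}

\section{Sharpness of the assumptions}\label{sec:examples}

The examples are diagonal systems in the plane, of the kind studied in
\cite{FL,SW}. Let $X_1=\partial_x$ and $X_j=b_j(x)\partial_y$ for $j\ge2$, and
put
\[
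b=\Bigl(\sum_jb_j^2\Bigr)^{1/2},\qquad m(x,\rho)=\max_{|t-x|\le\rho}b(t).
\]
Let $\mathcal R(x,\rho)$ be the open rectangle centered at $(x,0)$ with
half-sides $\rho$ and $\rho\,m(x,\rho)$. Provided $m>0$,
\begin{equation}\label{rect}
\mathcal R(x,\rho/4)\subset B((x,0),\rho)\subset\mathcal R(x,\rho).
\end{equation}
The second inclusion is clear. For the first, move horizontally to a point
where $b=m(x,\rho/4)$, then vertically, and then horizontally again.

\begin{theorem}\label{thm:sharp}
For every $s>1$ there are three vector fields in $\R^2$, of class $C^\gamma$
for all $\gamma<s-1$ and satisfying {\rm(C$_s$)}, with the following
properties.
\begin{itemize}
\item[(i)] The doubling condition fails in every neighborhood of the origin.
\item[(ii)] For no choice of $c$, $\lambda\ge1$ and $1\le q<\infty$ does
\[
\fint_B|u-u_B|\le c\rho\Bigl(\fint_{\lambda B}|Xu|^q\Bigr)^{1/q}
\]
hold for all smooth $u$ and all small balls $B$, of radius $\rho$, near the
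origin.
\item[(iii)] If $s=r$ is an integer, then $X_1,X_2$ are smooth and satisfy
H\"ormander's condition of step $r$, and all the commutators of length at most
$r$ belong to $L^q_{\rm loc}$ for every $q<\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $b_2(x)=x^{s-1}$ if $s$ is an integer, and $b_2(x)=|x|^{s-1}$ otherwise.
Then $m(x,\rho)\ge\rho^{s-1}$, so \eqref{rect} gives (C$_s$). Choose
$\chi\in C_0^\infty(-1,1)$ with $0\le\chi\le\chi(0)=1$, and put
\[
x_k=2^{-k},\qquad M_k=kx_k^{s-1},\qquad
b_3(x)=\sum_{k\ge10}M_k\,\chi\Bigl(\frac{k(x-x_k)}{x_k}\Bigr).
\]
The terms have disjoint supports. The $C^\gamma$ norm of the $k$-th term is
$O(k^{1+\gamma}x_k^{s-1-\gamma})$, which is summable for $\gamma<s-1$. If
$s=r$, its $W^{r-1,q}$ norm is $O(k^rx_k^{1/q})$, which is also summable. This
proves the regularity assertions and (iii).

Take $x=3x_k/2$ and $\rho=x_k/4$. For large $k$ the function $b_3$ vanishes on
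$[x-\rho,x+\rho]$, so $m(x,\rho)\le CM_k/k$, whereas $m(x,2\rho)\ge M_k$. By
\eqref{rect}, $|B((x,0),8\rho)|\ge ck|B((x,0),\rho)|$. This proves (i).

For (ii), take $u=y$ and $B=B((x_k,0),\rho)$ with $\rho=x_k/(4\lambda)$. On
$[3x_k/4,5x_k/4]$ we have $b\le CM_k$, and $b\le CM_k/k$ outside an interval of
length $2x_k/k$. By \eqref{rect}, both $B$ and $\lambda B$ lie between two
rectangles centered at $(x_k,0)$, with sides comparable to $x_k$ and $x_kM_k$.
By symmetry $u_B=0$. Hence, with constants depending on $\lambda$ and $q$,
\[
\fint_B|u-u_B|\ge c\rho M_k,\qquad
\Bigl(\fint_{\lambda B}|Xu|^q\Bigr)^{1/q}\le CM_kk^{-1/q}.
\]
Letting $k\to\infty$ proves (ii).
\end{proof}

This completes the proof of Theorem \ref{thm:intro}.

\begin{remark}
In Corollary \ref{cor:intro}, condition (H$_r$) cannot be replaced by the
requirement that the commutators span a.e., even with uniform bounds. Let
\[
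Z=\{0\}\cup\{x_k(1+j/(2k)):\ k\ge1,\ 0\le j\le k\},
\]
and take $X_1=\partial_x$, $X_2=\operatorname{dist}(x,Z)\,\partial_y$. These
fields are Lipschitz, and $[X_1,X_2]=\pm\partial_y$ a.e. But for $x=5x_k/4$ and
$\rho=x_k/4$ we have $m(x,2\rho)\ge k\,m(x,\rho)$, so the doubling condition
fails.
\end{remark}

\section{Applications}\label{sec:appl}

In this section we assume (A$_s$) and (C$_s$) with $s\ge2$. This covers the
fields of Corollary \ref{cor:intro}, with $s=r$.

\subsection{Sobolev embedding and Moser's iteration}

In \cite[\S8]{BBP} several results are deduced from the general theorems
\cite[Theorem 13.1]{HK} and \cite[Theorem 8]{SW}. The deduction uses three
properties of a locally Lipschitz system: \eqref{doubling}, \eqref{poincare},
and the fact that $d$ induces the Euclidean topology. Those results are
therefore valid under our assumptions.

Explicitly, for $1\le q<\infty$ there is $k>1$ such that, for the small balls
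$B$ of radius $\rho$ centered in $\Omega'$,
\begin{align*}
\Bigl(\fint_B|u-u_B|^q\Bigr)^{1/q}&\le c\rho\Bigl(\fint_B|Xu|^q\Bigr)^{1/q},
&&u\in C^\infty(B),\\
\Bigl(\fint_B|u|^{kq}\Bigr)^{1/(kq)}&\le c\rho\Bigl(\fint_B|Xu|^q\Bigr)^{1/q},
&&u\in C_0^\infty(B).
\end{align*}
Moreover, let $(a_{ij})$ be a bounded, measurable, symmetric and uniformly
positive matrix. Then the weak solutions of $\sum X_i^*(a_{ij}X_ju)=0$ are
locally H\"older continuous, and the positive ones satisfy Harnack's inequality
on small balls.

\subsection{The endpoint subelliptic estimate}

For the nonsmooth fields of step $r$ considered in \cite{MM2,MM3}, a
subelliptic estimate is proved there for every order smaller than $1/r$. Our
results give the endpoint.

\begin{theorem}
For every $\Omega'\Subset\Omega$ there is $c$ such that
\[
\|u\|_{H^{1/s}(\R^p)}\le c\,(\|Xu\|_{L^2}+\|u\|_{L^2}),
\qquad u\in C^1_0(\Omega').
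\]
\end{theorem}

\begin{proof}
Applying \eqref{poincare} on the balls $B(x,2^{-j}\sigma)$ and summing, we get
\[
\mu_\sigma(x)\le C\sum_{j\ge0}2^{-j}\sigma\fint_{B(x,2^{-j}\lambda\sigma)}|Xu| .
\]
By Jensen's inequality and Fubini's theorem, as in \eqref{fubini}, these
averages are uniformly bounded on $L^2$. Together with \eqref{pointwise} and
(C$_s$), this yields
\begin{equation}\label{nikolskii}
\|u(\cdot+h)-u\|_2\le C|h|^{1/s}\|Xu\|_2
\end{equation}
for small $h$ and all $u\in C^1_0$ supported near $\overline{\Omega'}$.

Let $\chi=\Delta\phi$, with $\phi$ as in \S\ref{sec:holder}. For $k\ge k_0$,
with $k_0$ large, put $\chi_k(x)=2^{kp}\chi(2^kx)$ and $u_k=u*\chi_k$. Since
$\int\chi=0$, inequality \eqref{nikolskii} applied to $u_k$ gives
\[
\|u_k*\chi_k\|_2\le C2^{-k/s}\|Xu_k\|_2 .
\]
An integration by parts shows that $X_iu_k(x)-((X_iu)*\chi_k)(x)$ equals
\[
-\int\dive_z\bigl[\chi_k(x-z)(X_i(x)-X_i(z))\bigr]\,(u(z)-u(x))\,dz .
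\]
The divergence is $O(2^{kp})$ and vanishes for $|x-z|>2^{-k}$. By
\eqref{nikolskii}, this expression has $L^2$ norm at most $C2^{-k/s}\|Xu\|_2$.
Therefore
\[
\sum_{k\ge k_0}2^{2k/s}\|u*\chi_k*\chi_k\|_2^2
\le C\sum_{k\ge k_0}\|(Xu)*\chi_k\|_2^2+C\|Xu\|_2^2\le C\|Xu\|_2^2 ,
\]
where the last step uses Plancherel's theorem and
$\sum_k|\widehat\chi(2^{-k}\xi)|^2\le C$. Finally, $\widehat\chi$ has no zeros
in a punctured neighborhood of the origin. So
$\sum_{k\ge k_0}2^{2k/s}|\widehat\chi(2^{-k}\xi)|^4\ge c|\xi|^{2/s}$ for large
$|\xi|$, and the theorem follows.
\end{proof}

\section{Appendix: pull-back by a Lipschitz flow}

\begin{proof}[Proof of Lemma \ref{lem:pull}]
Put $Z_t=\sum a_i(t)X_i$ and $\Phi_t=\Phi^a_t$. Differentiate
\[
\Phi_t(x)=x+\int_0^tZ_\tau(\Phi_\tau x)\,d\tau
\]
with respect to $x$, in the sense of distributions. The maps $\Phi_\tau$ are
bilipschitz, so the chain rule applies a.e. Hence $D\Phi_t(x)$ has a
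representative $J(t,x)$ which, for a.e.\ $x$, is Lipschitz in $t$ and solves
$\dot J=DZ_t(\Phi_tx)J$ with $J(0,x)=\id$. If $Y$ is smooth, then
\[
\frac d{dt}\bigl(J^{-1}Y(\Phi_t)\bigr)
=J^{-1}(DY\,Z_t-DZ_t\,Y)(\Phi_t)=\Phi_t^*[Z_t,Y],
\]
which is the required formula.

In the general case let $Y_\eps=Y*\phi_\eps$. We use Friedrichs' lemma (see
\cite[Lemma II.1]{DL}): if $X$ is Lipschitz and $f\in L^\infty_{\rm loc}$, then
\[
X\cdot\nabla(f*\phi_\eps)-(X\cdot\nabla f)*\phi_\eps\to0
\qquad\text{in }L^1_{\rm loc}.
\]
The distribution $X_i\cdot\nabla Y=[X_i,Y]+DX_i\,Y$ is a locally bounded
function. It follows that $Y_\eps\to Y$ and $[X_i,Y_\eps]\to[X_i,Y]$ in
$L^1_{\rm loc}$. The operators $\Phi_\tau^*$ are continuous on $L^1_{\rm loc}$,
uniformly in $\tau$, so we can pass to the limit in the formula for $Y_\eps$.
\end{proof}

\end{document}
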